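\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\title[Fano threefolds of degree 22]{On Fano threefolds of degree $22$ with at most one node}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\He}{\operatorname{He}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
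\newcommand{\sE}{\mathcal{E}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\MK}{\mathcal{M}^{\mathrm{K}}}
\newcommand{\bN}{\overline{\mathcal{N}}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\IV}{\mathrm{IV}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Prime Fano threefolds of degree $22$ with one node form four families, and their general
members are known to admit K\"ahler-Einstein metrics. We decide K-semistability and the
existence of K\"ahler-Einstein metrics for every prime Fano threefold of degree $22$ with at
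most one node. In two of the four families all members are K-semistable. Each of the other two
contains an explicit K-unstable locus of codimension three.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro_section}

Let $X$ be a \emph{prime Fano threefold of degree $22$}, that is, a complex Fano threefold with
terminal Gorenstein singularities, $\Pic(X)=\Z[-K_X]$ and $(-K_X)^3=22$. Mukai showed that the
nonsingular ones are the varieties of $3$-dimensional subspaces of $\C^7$ isotropic for a net of
skew forms \cite{Muk,BKM}. We write $U\subset\Gr(3,21)$ for the set of nets whose zero scheme is
a nonsingular threefold. Tian \cite{Tian} found members of this family without
K\"ahler-Einstein metrics. On the other hand, Donaldson, Cheltsov--Shramov and Fujita proved the
following.

\begin{thm}[{\cite{Don07,CS,Fuj}}]\label{old_thm}
If $X$ is nonsingular and $\G_m\subset\Aut(X)$, then $X$ admits K\"ahler-Einstein metrics.
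\end{thm}

This family of threefolds has singular limits, so it is natural to ask the same question for
singular $X$. All singular points of $X$ are nodes (Lemma \ref{node_lemma}). Prokhorov
\cite[Theorem 1.2]{Pro16} showed that a one-nodal $X$ has a small resolution $Y\to X$, with
exceptional curve $\ell$, of one of the following four \emph{types}. We denote the image of $\ell$
by the same letter.
\begin{itemize}
\item[(I)] $Y$ is the blowup of $\pr^3$ along a smooth rational quintic $C$ lying on no quadric,
and $\ell$ is the quadrisecant line of $C$.
\item[(II)] $Y$ is the blowup of a smooth quadric $Q\subset\pr^4$ along a nondegenerate smooth
rational quintic $C$, and $\ell$ is the trisecant line of $C$.
\item[(III)] $Y$ is the blowup of the quintic del Pezzo threefold $V_5$ along a smooth rational
quartic $C$, and $\ell$ is the bisecant line of $C$ contained in $V_5$.
\item[(IV)] $Y$ is a $\pr^1$-bundle over $\pr^2$. It is determined by a morphism
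$f\colon\pr^1\to\pr^1$ of degree $5$ (see \S\ref{blowup_section}).
\end{itemize}
Each family has dimension five. A general member of each is K-polystable, by Denisova and
Kaloghiros \cite{DK} (and by \cite{ACC} for type IV). Kaloghiros, Liu, Petracci and Zhao
\cite{KLPZ} proved that these four families give the whole boundary of the K-moduli stack. These
results do not say which members are K-semistable. We answer that question here.

Recall that a Fano variety admits (weak) K\"ahler-Einstein metrics if and only if it is
K-polystable \cite{LXZ,Xu}. Let $Z\subset V_5$ be the closed orbit of $\Aut(V_5)=\PGL_2$, a
rational normal sextic. Up to $\PGL_2$, there is a unique $\G_m$-invariant smooth rational quartic
$C^\circ\subset V_5$ (see \S\ref{proof_section}). We write $(\ell\cdot C)_p$ for the length of
$\ell\cap C$ at $p$.

\begin{thm}\label{main_thm}
Let $X$ be a prime Fano threefold of degree $22$ with at most one singular point.
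\begin{itemize}
\item[(0)] If $X$ is nonsingular, then $X$ is K-semistable. It is K-polystable if and only if
the $\PGL_7$-orbit of its net is closed in $U$. This holds whenever $\G_m\subset\Aut(X)$.
\item[(I)] If $X$ is of type $\I$, then $X$ is K-semistable. It is K-polystable if and only if
$\ell\cap C$ consists of at least two points.
\item[(II)] If $X$ is of type $\II$, then $X$ is K-unstable if and only if some $p\in C$ satisfies
\[
(\ell\cdot C)_p=3\quad\text{and}\quad(T_pQ\cdot C)_p=5.
\]
If some $p$ satisfies $(\ell\cdot C)_p=2$ and $(T_pQ\cdot C)_p=4$, then $X$ is K-semistable but
not K-polystable. In all other cases $X$ is K-stable.
\item[(III)] If $X$ is of type $\III$, then $X$ is K-unstable if and only if $C$ is tangent to $Z$.
It is K-polystable if and only if $\ell$ is not tangent to both $C$ and $Z$, and $C^\circ$ does
not lie in the boundary of the $\PGL_2$-orbit of $C$.
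\item[(IV)] If $X$ is of type $\IV$, then $X$ is K-semistable. It is K-polystable unless $f$ has
exactly one point of total ramification.
\end{itemize}
\end{thm}

Part (0) is the picture proposed by Donaldson \cite{Don08}. We include it because it follows
quickly from the same argument and contains Theorem \ref{old_thm}. The main work concerns the
singular cases. They show that K-semistability can be destroyed by a single node, and that it is
not constant in equisingular families. For example, the curve and the quadric
\[
C=\{(s^5:s^4t:s^3t^2:st^4:t^5)\},\qquad Q=\{y_0y_4-y_1y_3+y_0y_3-y_2^2=0\}
\]
give a K-unstable threefold of type II. We do not classify the K-semistable threefolds with two or
more nodes.

The proof compares two limits of one family by means of the CM line bundle $\lambda$. A
K-semistable limit minimizes the CM degree \cite{BX,Hat}. So $X$ is K-semistable if a section of
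$\lambda$ that is nonzero at $X$ extends over the K-moduli stack. Building on \cite{KLPZ}, we write
$\lambda$ as a combination of the four boundary divisors in a one-parameter family of ways
(Proposition \ref{sigma_prop}). This settles (0), (I) and (IV). For types II and III one
coefficient is forced to be negative. We cancel the pole by explicit invariants of binary forms
(\S\ref{inv_section}), and the common zeros of these invariants are exactly the K-unstable
threefolds.

\section{Nodal threefolds and K-moduli}\label{nodal_section}

In this section, we collect what we need about the boundary of the K-moduli stack. We refer to
\cite{Xu} for the general theory. Put $H:=-K_X$. For Weil divisors on $X$, we set
\begin{gather*}
\deg D:=H^2\cdot D,\qquad
\langle D,D'\rangle:=\deg D\deg D'-22\,H\cdot D\cdot D',\\
n(D):=\langle D,D\rangle.
\end{gather*}
We use the same notation for classes on an anticanonical K3 surface. By the Hodge index theorem,
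the form $\langle\ ,\ \rangle$ is positive semidefinite.

Let $h$ be the pullback to $Y$ of the hyperplane class, and let $E$ be the exceptional divisor over
$C$. For one-nodal $X$ of type $T$, Prokhorov's description gives $\Cl(X)=\Z H\oplus\Z D$, where
$D$ is as follows.
\[
\begin{array}{c|cccc}
T&\I&\II&\III&\IV\\ \hline
D&h&2h-E&h-E&(H-h)/2\\
d_T:=\deg D&11&9&6&5\\
n_T:=n(D)&33&37&36&25
\end{array}
\]

By \cite{Nam,JR}, the deformation space of any prime Fano threefold $X$ of degree $22$ is smooth
over the product of the deformation spaces of its singular points, and its smoothings are again
prime of degree $22$. The \emph{type} of a node $p\in X$ is the type of the threefold obtained by
smoothing all the other singular points.

\begin{lemma}\label{node_lemma}
Every singular point of $X$ is a node. For each node $p$, of type $T$, there is a class
$D_p\in\Cl(X)$ with $\deg D_p=d_T$ and $n(D_p)=n_T$ which generates the local class group at $p$
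and is Cartier elsewhere.
\end{lemma}

\begin{proof}
Take a smoothing with smooth total space. As $H^3(X_t,\Q)=0$, the vanishing cohomology at $p$
embeds into $H^4(X,\Q)$, so its monodromy is trivial. The Lefschetz number of the monodromy is then
$1-\mu$, where $\mu$ is the Milnor number, and it is zero by \cite{AC}. Thus $p$ is a node.

Now keep $p$ and smooth the other nodes, with total space smooth at them. The specialization of
the class $D$ has the required properties.
\end{proof}

In particular $X$ has $\rank\Cl(X)-1$ nodes. If $F$ has local class $c_pD_p$ at each node $p$,
then $F-\sum c_pD_p$ is Cartier. Hence
\begin{equation}\label{cong_eq}
\deg F\equiv\sum_pc_p\deg D_p\pmod{22}.
\end{equation}
We use this congruence to recognize types.

Let $\MK$ be the reduced stack of K-semistable degenerations of nonsingular prime Fano threefolds
of degree $22$. It has affine diagonal and a proper good moduli space. Let $\sM$ be the union of
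$\MK$ and the stack of all prime Fano threefolds of degree $22$. Let $\Delta_T\subset\sM$ be the
closure of the one-nodal locus of type $T$. Each $\Delta_T$ meets $\MK$ by \cite{DK}.

\begin{thm}[{\cite[\S 1]{KLPZ}}]\label{KLPZ_thm}
\begin{enumerate}
\item The stack $\MK$ is smooth. Its members are Gorenstein with $H$ very ample, and the singular
members are those lying on $\bigcup_T\Delta_T$.
\item A member of $\MK$ either has at most nodes, or is singular along a curve. Its singular locus
contains no line.
\item Consider the stack of pairs $(X,S)$ with $X\in\MK$ and $S\in|H|$ a K3 surface with Du Val
singularities. The map $(X,S)\mapsto(S,H|_S)$ is an open immersion into the moduli stack of
polarized K3 surfaces of degree $22$. Its image lies in the union of the Brill--Noether general
locus and the four Noether--Lefschetz divisors of discriminants $n_T$.
\end{enumerate}
\end{thm}

The Noether--Lefschetz divisors of discriminant less than $44$ are irreducible and are determined
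by their discriminants. They are the eleven components of the complement of the Brill--Noether
general locus \cite{GLT}. By (3), the preimage of the one of discriminant $n_T$ is irreducible, so
it is the divisor lying over $\Delta_T$. We obtain the following statement.
\begin{itemize}
\item[$(*)$] If a class $D$ on the minimal resolution of $S$ has $0<n(D)<44$, then $n(D)=n_T$ and
$X\in\Delta_T$ for some $T$. Conversely, if $X\in\Delta_T$, then such a class exists.
\end{itemize}

The stack $\sM$ is smooth. Near a nodal member, $\sum\Delta_T$ has normal crossings, with one
branch for each node.

\begin{lemma}\label{two_lemma}
\begin{enumerate}
\item The non-nodal singular members have codimension at least $3$ in $\MK$.
\item Let $X\in\MK$ have exactly two nodes. Their types are not $(\I,\I)$, $(\I,\IV)$ or
$(\IV,\IV)$. If they are not $(\II,\I)$ or $(\III,\IV)$, then $X$ contains no surface of degree at
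most $2$.
\item $\Delta_\I\cap\Delta_\IV\cap\MK=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a component of this locus has codimension at most $2$, and take a very general
pair $(X,S)$ over it. By Theorem \ref{KLPZ_thm}~(3), the minimal resolution of $S$ has Picard rank
at most $3$. The singular curve of $X$ has degree at least $2$, so the resolution contains two
disjoint $(-2)$-curves $e_1,e_2$ orthogonal to $H$. Then every class $D$ satisfies
$n(D)=11((D\cdot e_1)^2+(D\cdot e_2)^2)$. This is never one of the $n_T$, contrary to $(*)$.

(2) Let $p,q$ be the nodes, and let $S\in|H|$ be general. Then $S$ is smooth and
$\Cl(X)\to\Pic(S)$ is injective \cite{RS}. So $x:=\langle D_p,D_q\rangle$ satisfies
\[
x^2<n(D_p)n(D_q),\qquad x\equiv\deg D_p\deg D_q\pmod{22}.
\]
For $(\I,\IV)$ we get $x=\pm11$ and $n(D_p\mp D_q)=36$. Then $X\in\Delta_\III$ by $(*)$, which is
absurd. For $(\I,\I)$ we get $x=\pm11$, and for $(\IV,\IV)$ we get $x\in\{3,-19\}$. If $x=-19$, then
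$n(D_p+D_q)=12$, contrary to $(*)$. In the remaining cases, one of $D_p\pm D_q$ has $n=44$ and
degree divisible by $22$. This gives a $(-2)$-class on $S$ orthogonal to the ample class $H$,
which is impossible.

A plane or an irreducible quadric surface in $X$ has local class $0$ or $\pm1$ at a node, because
its projectivized tangent cone is a line or a smooth conic. For the pairs of degrees
$(9,9)$, $(9,6)$, $(9,5)$, $(6,6)$, $(6,11)$, the right side of \eqref{cong_eq} is then never $1$
or $2$ modulo $22$.

(3) Two divisors on a smooth stack meet in codimension $2$, so this follows from (1) and (2).
\end{proof}

\section{On the four families}\label{blowup_section}

In this section, we parametrize the four families and describe the simplest degenerations of
types II and III.

\subsection*{Type I}
Let $\sN_\I$ be the stack of all nondegenerate smooth rational quintics in $\pr^3$. These curves
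are the projections of the rational normal quintic from lines missing its secant threefold. So
$\sN_\I$ is the quotient by $\PGL_2$ of an affine open subset of $\Gr(4,6)$. Each $C$ is cut out by
quartics \cite{GLP}, so $Y$ is a weak Fano threefold. A divisor contracted by $|-K_Y|$ is a fixed
component of the system $|3h-E|$, which has dimension at least $3$. Having degree zero, it is
proportional to $2h-E$, so it is a quadric containing $C$. Thus the anticanonical model $X$ is
one-nodal unless $C$ lies on a quadric, and this happens in codimension $2$.

\subsection*{Type IV}
Here $|D|$ is a pencil with base scheme $\ell$, and $D\cdot\ell=-1$, $h\cdot\ell=2$. We have
$Y=\pr(\sE)$, where $\sE$ is the direct image of $\sO(D)$ and $c_1(\sE)=2$. The curve $\ell$ is the
projectivization of the cokernel of $\sO^{\oplus2}\to\sE$. Hence this cokernel is a line bundle of
degree $-1$ on a smooth conic $\Omega\simeq\ell$. Dualizing, we get
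\[
0\to\sE^\vee\to\sO_{\pr^2}^{\oplus2}\to\sO_{\Omega}(5\,\mathrm{pt})\to0,
\]
and so a morphism $f\colon\Omega\to\pr^1$ of degree $5$. Conversely, any such $f$ defines $Y$, and
$-K_Y=2D+h$ is nef and trivial only on $\ell$. Thus the stack $\sN_\IV$ of threefolds of type IV is
the quotient by $\PGL_2$ of the affine variety of base point free pencils of binary quintics.

\subsection*{Types II and III}
Let $\sN_\II$ and $\sN_\III$ be the stacks of pairs $(Q,C)$ and $(V_5,C)$ as in
\S\ref{intro_section}. More generally, let $W$ be a quadric or a quintic del Pezzo threefold with
at most one node. Write $-K_W=rh$, so that $r=3$ or $r=2$.

\begin{lemma}\label{nef_lemma}
Let $(W,C)$ be a flat limit of such pairs, with $C$ a local complete intersection curve in the
smooth locus of $W$. Let $\ell\not\subset C$ be a line in the smooth locus that meets $C$ in length
$r$. Assume that, outside $\ell$, the curve $C$ is cut out by hypersurfaces of degree $r-1$. Then
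the blowup $Y$ of $W$ along $C$ has $-K_Y$ nef, and $\ell$ is its only $K$-trivial curve.
\end{lemma}

\begin{proof}
We have $-K_Y=h+((r-1)h-E)$. The second summand is ample over $W$, and $\ell$ is the only curve in
its base locus with positive $h$-degree. Finally $-K_Y\cdot\ell=0$.
\end{proof}

If $C$ is at most nodal, the anticanonical model $X$ is therefore a prime Fano threefold of degree
$22$. Its nodes are the image $p$ of $\ell$ and one node for each node of $W$ or $C$.

Suppose that $W$ is smooth and $C=C'\cup C''$ has one node, where $C'$ has degree $i$ and meets
$\ell$ once. The exceptional divisor $F$ over $C'$ has degree $ri+1$. The class $F-h$ is Cartier at
$p$ and generates the local class group at the second node. Since $\deg h=13$ for $r=3$ and
$\deg h=16$ for $r=2$, the congruence \eqref{cong_eq} gives the type of the second node:
\begin{equation}\label{type_eq}
\begin{array}{c|cccc}
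(r,i)&(3,1)&(3,2)&(2,1)&(2,2)\\ \hline
\deg(F-h)&-9&-6&-13&-11\\
\text{type}&\II&\III&\II&\I
\end{array}
\end{equation}

Next, let $C\subset\pr^4$ be a nondegenerate smooth rational quintic. It is the projection of the
rational normal quintic from a binary form off the secant variety. The apolar ideal of this form is
generated by a cubic $z$ and a quartic $\varphi$ without common root, and $C$ is embedded by the
quintics in the ideal $(z,\varphi)$. So $C$ lies on a canonically determined smooth cubic scroll
\[
\Sigma=\left\{\rank\begin{pmatrix}u_1&x_0&x_1\\u_2&x_1&x_2\end{pmatrix}\le1\right\},
\]
which is parametrized by $(u_1,u_2,x_0,x_1,x_2)=(wx,wy,x^2,xy,y^2)$. On $\Sigma$, the curve $C$ is
$\{wz+\varphi=0\}$. The trisecant $\ell$ is the directrix $\{x_0=x_1=x_2=0\}$, and
$C+\ell\in|\sO_\Sigma(2)|$. The quadrics through $C$ form a $\pr^3$ and cut out $C\cup\ell$. Those
containing $\Sigma$ form a plane.

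Let $Q\supset C$ have rank $4$, with vertex off $C\cup\ell$. Its two pencils of planes cut pencils
of degrees $k$ and $5-k$ on $C$, where $k\in\{3,4\}$. If $k=4$, then $Q$ is the determinant of
$\left(\begin{smallmatrix}xa&xb\\ya&yb\end{smallmatrix}\right)$ for two quartics
$a,b\in(z,\varphi)$, so $Q\supset\Sigma$. The converse is clear. The plane of $Q$ through $\ell$
belongs to the pencil of degree $k$. So a general plane of that pencil misses $\ell$, and it has
degree $9-k$ on $X$. Hence
\begin{equation}\label{cone_eq}
\text{the second node has type IV if $Q\supset\Sigma$, and type III otherwise.}
\end{equation}

We will use two results on a birational elementary $K$-negative contraction of a smooth variety
\cite[(4.1) and the Theorem in the introduction]{AW}. If all fibers have dimension at most $1$, it
is the blowup of a smooth variety along a smooth center of codimension $2$. In dimension four, each
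component of an isolated $2$-dimensional fiber has anticanonical degree at most $2$.

\begin{lemma}\label{extend_lemma}
Let $X\in\MK$ have exactly two nodes $p,q$, where $p$ has type $T\in\{\II,\III\}$. Assume that their
types are not $(\II,\I)$ or $(\III,\IV)$. Then the description by pairs $(W,C)$ extends over the
branch of $\Delta_T$ defined by $p$, with smooth total spaces. For the pair corresponding to $X$,
the curve $C$ lies in the smooth locus of $W$, and $W$ and $C$ together have exactly one singular
point, which is a node.
\end{lemma}

\begin{proof}
Let $B$ be a smooth chart of the branch. Let $\sY\to B$ be the family obtained by resolving $p$ as
in \S\ref{intro_section}. Its total space is smooth, its fibers are irreducible, and its relative
Picard rank is $2$.

First restrict to a curve in $B$ transversal to the branch of $q$. One extremal ray of the
resulting fourfold is spanned by $\ell$, and the other is $K$-negative. The contraction of the
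second ray is birational, and its $2$-dimensional fibers are isolated. Such a fiber would give a
surface of degree at most $2$ in $X$, contrary to Lemma \ref{two_lemma}. So the contraction is a
smooth blowup. In particular it is divisorial and is defined by $h$.

It follows that $h$ is nef on the central fiber $Y$, with fibers of dimension at most $1$. After
shrinking $B$, it contracts $\sY$ to a smooth $\sW\to B$, and $\sY$ is the blowup of a smooth
$\sC\subset\sW$. If the central fiber $W$ were singular at a point of $C$, then $Y$ would be
singular along a curve. So $C=\{u=g(x,y)=0\}$ in local coordinates on $W$, and the singularities of
$Y$ over $C$ have the form $uv=g(x,y)$. Since $Y$ has exactly one node, the last assertion follows.
\end{proof}

\section{On the CM line bundle}\label{CM_section}

In this section, we turn K-semistability into a question about orders of poles. For a family
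$\pi\colon\sX\to B$ of Fano threefolds, the CM line bundle $\lambda$ has class
$-\pi_*((-K_{\sX/B})^4)$. By a section of $\lambda$ we mean a rational root of a section of some
power of $\lambda$. Families are always $\Q$-Gorenstein with klt Fano fibers.

The next lemma is the Fano case of the CM minimization principle \cite{WX,Hat}. We include a
proof; the first half follows the method of Blum and Xu \cite{BX}.

\begin{lemma}\label{min_lemma}
Let $\sX$ and $\sX'$ be families over a smooth pointed curve $(B,0)$ which are isomorphic over
$B\setminus\{0\}$. Let $\sigma$ be a nonzero rational section of $\lambda$. If $X'_0$ is
K-semistable, then the orders at $0$ satisfy $\ord_{\sX'}\sigma\le\ord_{\sX}\sigma$. If equality
holds, then $X_0$ is K-semistable.
\end{lemma}

\begin{proof}
Let $t$ be a local parameter and let $m$ be sufficiently divisible. Choose a local basis
$s_1,\dots,s_N$ of $\pi'_*\sO(-mK_{\sX'/B})$ such that the $t^{-p_i}s_i$ form a basis of
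$\pi_*\sO(-mK_{\sX/B})$. Let $a\ge0$ be the log discrepancy of the divisor $X_0$ over
$(\sX',X'_0)$. The divisor of $s_i$ on $\sX'$ has order $p_i+ma$ along $X_0$.

The divisor $\Gamma_m=\frac1{mN}\sum\ddiv s_i$ restricts to a basis type divisor on $X'_0$. By
inversion of adjunction, $(\sX',X'_0+\delta_m(X_0')\Gamma_m)$ is lc near $X'_0$. Thus
\[
\delta_m(X'_0)\Bigl(a+\frac{1}{mN}\sum p_i\Bigr)\le a.
\]
As $\delta_m(X'_0)\to\delta(X'_0)\ge1$, we get $\lim m^{-4}\sum p_i\le0$. By the Knudsen--Mumford
expansion, this limit is $\frac1{24}(\ord_{\sX'}\sigma-\ord_{\sX}\sigma)$.

Suppose that $X_0$ is K-unstable. Embed $\sX$ so that it defines an arc $x(t)$ in a Hilbert scheme,
and so that a one-parameter subgroup $\gamma$ induces a special test configuration of $X_0$ with
CM weight $e<0$. For $k\gg0$, the arc $\gamma(t)x(t^k)$ tends to $\lim\gamma(t)x(0)$. Using a
$\gamma$-semi-invariant generator of $\lambda$ near this limit, we see that $\sigma$ has order
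$k\ord_\sX\sigma+e$ on the new arc. The first part gives
$k\ord_{\sX'}\sigma\le k\ord_\sX\sigma+e$, so the inequality is strict.
\end{proof}

By Mukai's theorem and the uniqueness of the Mukai bundle \cite{Muk,BKM}, the stack of nonsingular
members is $\sN_0:=[U/\PGL_7]$.

\begin{proposition}\label{sigma_prop}
For every $\alpha\in\Q$ there is a rational section $\sigma_\alpha$ of $\lambda$ on $\sM$ with
\[
\ddiv\sigma_\alpha=(25-2\alpha)\Delta_\I+\alpha\Delta_\II+(15-\alpha)\Delta_\III
+(5\alpha-16)\Delta_\IV.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Two hypersurfaces disjoint from $U$.} Let $\omega_1,\omega_2,\omega_3$ span a net.
The forms of rank at most $4$ form an irreducible variety of codimension $3$ and degree $14$. Let
$R$ be its Chow form. If $\dim\ker\omega_1\ge3$, then $\ker\omega_1$ contains a plane
$\langle v_1,v_2\rangle$ isotropic for the net. This plane lies in an isotropic $3$-space, at which
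the equation $\omega_1(v_1,v_2)=0$ has zero differential. Hence $R\ne0$ on $U$.

Let $R'$ be the determinant of the $21$ linear equations
\[
\omega_i(v_j,\cdot)=\omega_j(v_i,\cdot)\qquad(1\le i<j\le3)
\]
in $(v_1,v_2,v_3)\in(\C^7)^3$. This is a skew analogue of Toeplitz's invariant of a net of quadrics
(cf.\ \cite{Ott}). It has degree $7$ in the Pl\"ucker coordinates. Suppose that there is a nonzero
solution. The tensor $\omega_i(v_j,v_k)$ is symmetric in $i,j$ and skew in $j,k$, so it vanishes.
If the $v_j$ are independent, they span an isotropic space, and
$\omega_1(v_2,v_3)+\omega_2(v_3,v_1)+\omega_3(v_1,v_2)$ has zero differential there. Otherwise we
may assume $v_3=0$. Then either $\ker\omega_3$ contains the independent vectors $v_1,v_2$, or we may
assume $v_2=0$ and $\omega_2,\omega_3$ have the common kernel vector $v_1$. In both cases $R=0$.
Hence $R'\ne0$ on $U$.

It follows that $\Pic(U)$ is finite. As $\PGL_7$ has no characters, $\lambda$ has a nowhere
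vanishing section $\sigma$ on $\sN_0$. Write $\ddiv\sigma=\sum a_T\Delta_T$. The function
$u:=R'^2/R$ is a unit on $\sN_0$, and it is nonconstant because $R$ is irreducible. Its divisor on
$\sM$ is nonzero, since $\MK$ has no nonconstant regular functions.

\emph{Step 2. Three pencils.} For a family of pairs $\sC\subset\sW\to\pr^1$, put
$L=-K_{\sW/\pr^1}$ and $c_i=c_i(N_{\sC/\sW})$. The blowup formula gives
\[
\deg\lambda=-L^4+6L^2\cdot\sC-4L\cdot c_1+c_1^2-c_2.
\]
Let $\psi$ be the degree of $-K_{\sX/\pr^1}$ on the section of nodes $p$. The Hessian at $p$
identifies the square of the normal bundle of the corresponding branch with the square of
$-K_{\sX/\pr^1}|_p$. So $\Delta_T\cdot\pr^1$ is the number of additional nodes of type $T$, counted
with multiplicity, plus $\psi$ if $p$ has type $T$. Let $\mathsf f$ be the class of a fiber.

(a) Let $S\subset Q$ be a smooth quartic del Pezzo surface, the blowup of $\pr^2$ with line class
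$l$ and exceptional curves $e_1,\dots,e_5$. Take a general pencil of curves $C\in|2l-e_1|$. The
trisecant is $\ell=2l-\sum e_i$. Four members are a line plus a quartic, and three are a conic plus
a cubic.

(b) Let $S\subset V_5$ be a smooth hyperplane section and let $\ell\subset S$ be a line. Take a
general pencil in $|-K_S-\ell|$. Three members are a line plus a cubic, and two are pairs of conics.

In (a) and (b), the normal bundle of $\sC$ is an extension of line bundles of classes $(r-1)h$ and
$C+\mathsf f$. On $\sC$ we have $h^2=K_S^2$, $h\cdot(C+\mathsf f)=2h\cdot C$ and
$(C+\mathsf f)^2=3C^2$. The class of $\sC\cap(\ell\times\pr^1)$ on $\ell\times\pr^1$ is
$rh+\mathsf f$, so $\psi=-1$.

(c) Fix a general rational quintic $C\subset\pr^4$ and take a general pencil of quadrics through it.
The quadrics through $C$ that are singular at a point of $C\cup\ell$ form a set of dimension at most
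$1$ in $\pr^3$. This set includes those of rank $3$, because $\deg C$ is odd. So the five singular
members of the pencil are as in \eqref{cone_eq}. Exactly one of them contains $\Sigma$. It is a
simple root of the discriminant, since its vertex is not a base point of the pencil. Here
$L=3h-\mathsf f$, so $\psi=-1$. If $e$ is the class of a point of $C$, then
$c(N_{\sC/\sW})=(1+23e)/(1+10e+\mathsf f)$.

Lemma \ref{nef_lemma} applies to all members of the three pencils. Using \eqref{type_eq} and
\eqref{cone_eq}, we obtain the following table.
\[
\begin{array}{c|cccc|c|cccc}
&L^4&L^2\cdot\sC&L\cdot c_1&c_1^2-c_2&\deg\lambda&\Delta_\I&\Delta_\II&\Delta_\III&\Delta_\IV\\ \hline
\text{(a)}&0&36&54&45&45&0&3&3&0\\
\text{(b)}&0&20&26&19&35&2&3&-1&0\\
\text{(c)}&-135&-30&-28&-23&44&0&-1&4&1
\end{array}
\]
The solutions $(a_T)$ of the three equations $\deg\lambda=\sum a_T\,\Delta_T\cdot\pr^1$ form the
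line in the statement. The divisor of $u$ is a nonzero solution of the homogeneous equations. So
the sections $\sigma u^c$ with $c\in\Q$ give all the $\sigma_\alpha$.
\end{proof}

\begin{definition}
For $T\in\{0,\I,\II,\III,\IV\}$ we choose $\sigma^T=\sigma_\alpha$ as follows.
\[
\begin{array}{c|c|cccc}
T&\alpha&\Delta_\I&\Delta_\II&\Delta_\III&\Delta_\IV\\ \hline
0&5&15&5&10&9\\
\I&25/2&0&25/2&5/2&93/2\\
\II&0&25&0&15&-16\\
\III&15&-5&15&0&59\\
\IV&16/5&93/5&16/5&59/5&0
\end{array}
\]
The pullback of $\sigma^T$ trivializes $\lambda$ on $\sN_T$. For $T=\I$, this includes the curves on
quadrics, because they have codimension $2$.

Each $\sN_T$ is smooth and irreducible (for $T=\III$, see \S\ref{inv_section}). Its K-semistable
locus is open and nonempty, and the map from this locus to $\MK$ is representable, separated and
quasi-finite. Let $\bN_T$ be the normalization of $\MK$ in this locus. By Zariski's main theorem,
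the locus is open in $\bN_T$. We call the prime divisors in its complement \emph{boundary
divisors}.

For $T=0$ these are the four divisors $\Delta_{T'}$. For $T\neq0$, a general point of a boundary
divisor is a two-nodal threefold by Lemma \ref{two_lemma}. The \emph{type} of the divisor is then
the type $T'$ of the second node, and the order of $\sigma^T$ along it is the $(T,T')$ entry of the
table. A boundary divisor is \emph{relevant} unless $(T,T')$ is $(\II,\I)$ or $(\III,\IV)$.
\end{definition}

\begin{proposition}\label{crit_prop}
Let $F$ be a regular function on $\sN_T$, and put $\sN_F:=\{F\ne0\}$.
\begin{enumerate}
\item If $F\sigma^T$ has nonnegative order along every relevant boundary divisor, then all members
of $\sN_F$ are K-semistable.
\item Assume that these orders are positive. Assume also that $T=0$, or that $\sN_F$ is the quotient
of an affine variety by a reductive group. Then a member of $\sN_F$ is K-polystable if and only if
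it is a closed point of $\sN_F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Xi\subset\bN_T$ be the preimage of $\Delta_\I$ if $T=\II$, the preimage of $\Delta_\IV$ if
$T=\III$, and empty otherwise. By Lemma \ref{two_lemma}~(3), the section $\sigma^T$ is regular near
$\Xi$ and vanishes on $\Xi$. By normality, $F\sigma^T$ is regular on $\bN_T\setminus\Xi$.

(1) Take an arc $\sX$ in $\sN_F$ through the given member, with K-semistable generic fiber. Then
$\ord_\sX\sigma^T=0$. After a finite base change, there is another family $\sX'$ with the same
generic fiber and with $X'_0$ K-semistable. It lifts to $\bN_T$. Lemma \ref{min_lemma} gives
$\ord_{\sX'}\sigma^T\le0$, so $X'_0\notin\Xi$. As $F$ is a unit on the arc,
\[
\ord_{\sX'}\sigma^T=\ord_{\sX'}(F\sigma^T)\ge0.
\]
So equality holds in Lemma \ref{min_lemma}, and the given member is K-semistable.

(2) Apply the same argument to the constant arc and to the test configuration $\sX'$ which
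degenerates $X$ to a K-polystable threefold. It shows that $X'_0$ lies in the open substack
$\mathcal V\subset\bN_T\setminus\Xi$ where $F\sigma^T\ne0$.

We claim that $\mathcal V=\sN_F$. For $T=0$ this is Theorem \ref{KLPZ_thm}~(1). Otherwise, $\sN_F$
is cohomologically affine and $\mathcal V$ has affine diagonal. So the open immersion
$\sN_F\subset\mathcal V$ is affine, and its complement has pure codimension $1$. But $\mathcal V$
meets no boundary divisor, so the complement is empty.

Hence a closed point of $\sN_F$ is K-polystable. A non-closed point specializes to a K-semistable
threefold with a larger automorphism group, so it is not K-polystable.
\end{proof}

\section{On invariants of binary forms}\label{inv_section}

In this section, we construct functions on $\sN_\II$ and $\sN_\III$ which cancel the poles of
$\sigma^\II$ and $\sigma^\III$.

\subsection*{Type II}
A quadric containing the directrix $\ell$ of $\Sigma$ has the form
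\[
Q=u_1b_1+u_2b_2+c,
\]
where $b_1,b_2$ are linear and $c$ is quadratic in $x_0,x_1,x_2$. Substituting $(x^2,xy,y^2)$ for
these variables, we get binary forms
\[
z=xb_1+yb_2,\qquad\mu=\partial_yb_1-\partial_xb_2,\qquad\varphi=c(x^2,xy,y^2)
\]
of degrees $3$, $1$, $4$. The quadric cuts out $\ell+C$ on $\Sigma$, where $C=\{wz+\varphi=0\}$.
Thus $\sN_\II$ is the quotient of
\[
\{Q\in\pr^{11}\mid\det Q\cdot\Res(z,\varphi)\ne0\}
\]
by $\Aut(\Sigma)$. This group is generated by $\SL_2$, by the scalings of $w$, and by the group
$\G_a^2$ which adds a linear form in $x,y$ to $w$. The last group fixes $b=(b_1,b_2)$ and adds
multiples of $z$ to $\varphi$.

Let $\He(z)$ be the Hessian of $z$. Let $P$ be any one of
\[
\disc(z),\qquad\Res(\He(z),\mu),\qquad\Res(z,\mu),
\]
and let $J=(\varphi,\He(z)^2)$ be the invariant pairing of two quartics. For $z=x^3+y^3$, the
invariant $J$ is a multiple of the coefficient of $x^2y^2$ in $\varphi$. So $J$ is
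$\G_a^2$-invariant. The bidegrees of $P$, $J$, $\det Q$ and $\Res(z,\varphi)$ in $(b,c)$ are
$(4,0)$, $(4,1)$, $(4,1)$ and $(4,3)$. Hence
\[
F_J:=\frac{J}{\det Q},\qquad F_P:=\frac{P^2\Res(z,\varphi)}{(\det Q)^3}
\]
are regular functions on $\sN_\II$.

\begin{proposition}\label{II_prop}
Along every relevant boundary divisor of $\bN_\II$, the section $F_J^5\sigma^\II$ has nonnegative
order and $F_P^3\sigma^\II$ has positive order.
\end{proposition}

\begin{proof}
By Lemma \ref{extend_lemma}, a general point of the divisor is a pair $(Q,C)$ of one of the four
kinds below. We will prove the indicated bounds, which imply the assertion.
\[
\begin{array}{l|c|ccc}
&\text{type}&\ord\sigma^\II&\ord F_J&\ord F_P\\ \hline
Q\text{ nodal, }Q\not\supset\Sigma&\III&15&\ge-1&\ge-3\\
Q\text{ nodal, }Q\supset\Sigma&\IV&-16&\ge4&\ge6\\
C=\text{line}+\text{quartic}&\II&0&\ge0&\ge1\\
C=\text{conic}+\text{cubic}&\III&15&\ge-2&\ge-4
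\end{array}
\]

Suppose that $Q$ is nodal. The smooth curve $C$ is nondegenerate, since $\deg(h-E)=-4$. Along a
transversal arc, we may therefore keep the scroll $\Sigma$ fixed. The total space of the quadrics is
smooth, so $\det Q$ has order $1$. This proves the first row. If $Q\supset\Sigma$, then $z$ and
$\varphi$ vanish at the origin of the arc. So $P$, $J$ and $\Res(z,\varphi)$ have orders at least
$1$, $5$ and $7$, which proves the second row.

Suppose that $Q$ is smooth and $C$ is nodal. For each splitting of the degree, the pairs $(Q,C)$ in
$\pr^4$ form an irreducible family of dimension $14+14=28$, because $Q$ is homogeneous \cite{KP}.
Consider the surfaces
\[
\Sigma_t=\left\{\rank\begin{pmatrix}u_1&x_0&x_1\\u_2&tx_1&x_2\end{pmatrix}\le1\right\}.
\]
The surface $\Sigma_0$ is the union of a quadric surface containing $\ell$ and a plane. The pairs
$(\Sigma_1,\ell)$ and $(\Sigma_0,\ell)$ have $\PGL_5$-orbits of dimensions $18$ and $17$. A general
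quadric with $\Res(z,\varphi)=0$ cuts $\ell$, a line and a quartic on $\Sigma_1$. A general quadric
through $\ell$ cuts $\ell$, a conic and a cubic on $\Sigma_0$. In both cases the surface is recovered
from the genus two curve $C\cup\ell$, as the union of the spans of its canonical divisors. Since
$18+10=17+11=28$, these constructions give the general pairs of both families. The types follow
from \eqref{type_eq}.

In the first case $\det Q\ne0$ and $\Res(z,\varphi)=0$, which proves the third row. In the second
case, we use the arc $(Q,\Sigma_t)$ with $Q$ fixed. The substitution $x_0\mapsto tx_0$ turns
$\Sigma_t$ into $\Sigma$ and multiplies $\det Q$ by $t^2$. After it, $z$ has a simple root $y/x=O(t)$
and $\varphi\in(t,y)^2$. So $\Res(z,\varphi)$ has order at least $2$, and $F_J$, $F_P$ have orders at
least $-2$, $-4$ on the arc. The orders on the arc are a positive integer multiple of the orders
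along the divisor. This proves the last row.
\end{proof}

\subsection*{Type III}
We recall the projection from a line $\ell\subset V_5$ (see \cite[\S 5]{KPS}). It identifies the
blowup of $V_5$ along $\ell$ with the blowup of a smooth quadric $Q\subset\pr^4$ along a twisted
cubic $\Gamma$, and every such pair $(Q,\Gamma)$ occurs. The exceptional divisor $E_\ell$ maps onto
the hyperplane section of $Q$ spanned by $\Gamma$, and the fibers of $E_\ell\to\ell$ map to the
rulings bisecant to $\Gamma$. This hyperplane section is a cone if and only if $\ell$ is tangent to
$Z$. We choose coordinates with
\[
\Gamma=\left\{w=0,\ \rank\begin{pmatrix}x_0&x_1&x_2\\x_1&x_2&x_3\end{pmatrix}\le1\right\},
\qquad Q=q(x)+w\,m(w,x).
\]

A smooth rational quartic $C\subset V_5$ spans a $\pr^4$, which cuts out $C\cup\ell$. This $\pr^4$
projects to a plane $\Pi=\{f_1=f_2=0\}$, and $C$ projects to the conic $Q\cap\Pi$, which is disjoint
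from $\Gamma$.

Conversely, let $\Pi$ be any plane disjoint from $\Gamma$. The line $\Lambda:=\Pi\cap\{w=0\}$ is not
contained in $Q$, so $\Lambda\cap Q$ is not contained in a ruling. Therefore the conic $Q\cap\Pi$,
smooth or not, embeds into $V_5$ as a quartic $C$ with $C\cap\ell\simeq\Lambda\cap Q$. Lemma
\ref{nef_lemma} applies to this curve.

Put
\[
\delta_1=\det Q,\qquad\delta_2=\det(Q|_\Pi),\qquad\rho=\Res(f_1|_\Gamma,f_2|_\Gamma),
\]
where the determinant of a restriction means the determinant bordered by $f_1,f_2$. Then $\sN_\III$
is the quotient of
\[
\{(Q,\Pi)\in\pr^7\times\Gr(3,5)\mid\delta_1\delta_2\rho\ne0\}
\]
by the stabilizer of $\Gamma$ in $\PGL_5$.

We identify the quadrics $q$ through $\Gamma$ with binary quadratic forms, $\SL_2$-equivariantly.
The cone with vertex $v\in\Gamma$ corresponds to the form with double root $v$. Define
\[
P_0=\disc(q),\qquad P_1=\bigl(q^2,\operatorname{Jac}(f_1|_\Gamma,f_2|_\Gamma)\bigr),\qquad
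P_2=\det(Q|_\Lambda).
\]
All six polynomials are invariant under $\SL_2$ and under the translations $x_i\mapsto x_i+c_iw$.
Under the scalings of $Q$, of $f_1\wedge f_2$ and of $w$, the degrees of $\delta_1$, $\delta_2$,
$\rho$ and $P_k$ are $(5,0,2)$, $(3,2,2)$, $(0,3,0)$ and $(2,k,0)$. Hence
\[
F_k:=\frac{P_k^3\,\delta_2^3}{\delta_1^3\,\rho^{k+2}}\qquad(k=0,1,2)
\]
are regular functions on $\sN_\III$.

\begin{proposition}\label{III_prop}
Along every relevant boundary divisor of $\bN_\III$, the section $F_k^2\sigma^\III$ has nonnegative
order. The order is positive for $k=0,2$.
\end{proposition}

\begin{proof}
Let $X$ be a general point of the divisor, and let $(W,C)$ be the pair given by Lemma
\ref{extend_lemma}. We first extend the description by triples $(Q,\Gamma,\Pi)$ to $X$.

The line $\ell$ lies in the smooth locus of $W$. A plane in $W$ through $\ell$ would give a surface
of degree at most $2$ in $X$, so there is none. Hence the projection from $\ell$ defines a
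contraction of the blowup along $\ell$ with fibers of dimension at most $1$. As in Lemma
\ref{extend_lemma}, we get a family of pairs $(Q,\Gamma)$ with smooth total spaces. For the central
pair, $Q$ and $\Gamma$ together have at most one singular point, which is a node.

Let $S\in|H|$ be general. The class $D=h-E$ has square $0$ and degree $6$ on $S$. If it were not
nef, reflections would produce an isotropic class of smaller positive degree, and $(*)$ would give
$X\in\Delta_\IV$. So $|D|_S|$ is a free pencil. Since $D-H$ is not effective, $|D|$ is a pencil
without fixed components. Thus $C$ spans a $\pr^4$ which cuts out the cycle $C+\ell$ on $W$. This
defines $\Pi$, and the triple determines $(W,C)$.

The resulting map to the smooth stack of triples is representable, injective and birational, hence
\'etale. So our divisor corresponds to a component of one of the four divisors below. We will prove
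the indicated values, which imply the assertion.
\[
\begin{array}{l|c|cc}
&\text{type}&\ord\sigma^\III&\ord F_k\\ \hline
\delta_2=0&\I&-5&\ge3\\
\rho=0&\II&15&\ge-(k+2)\\
\delta_1=0&\II&15&\ge-3\\
\Gamma=\text{line}+\text{conic}&\III&0&\ge1,\,0,\,2\ \text{ for }k=0,1,2
\end{array}
\]

In the first two rows, $C$ is a pair of conics, respectively a line plus a cubic. The types are given
by \eqref{type_eq}. In the third row, take a general plane of $Q$ meeting $\Gamma$ twice. Its image
in $W$ is a quadric surface which meets each of $\ell$ and $C$ once. So it gives a divisor $F$ on $X$
with $\deg(F-h)=7-16=-9$, and the type is II by \eqref{cong_eq}. In the last row, take a general
hyperplane section of $Q$ through the conic component of $\Gamma$. Its image in $W$ is a quadric
surface which misses $\ell$ and meets $C$ twice. It has degree $6$ on $X$, so the type is III.

In the first three rows, the function defining the divisor has a simple zero and the other two of
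$\delta_1,\delta_2,\rho$ are units. This gives the orders. For the last row, we use the transversal
family
\[
\Gamma_t=\{w=x_0x_2-tx_1^2=x_0x_3-tx_1x_2=x_1x_3-x_2^2=0\},
\]
with general $Q_t\supset\Gamma_t$ and general $\Pi$. The substitution $x_0\mapsto tx_0$ turns
$\Gamma_t$ into $\Gamma$. After it, $\delta_1$, $\delta_2$ and $P_2$ have order $2$, and $\rho$ has
order $1$. At $t=0$, the quadric $q$ becomes the cone with vertex $v=(1:0:0:0)$, and $f_1,f_2$ both
vanish at $v$. So $P_0$ and $P_1$ vanish at $t=0$. The orders of $F_0,F_1,F_2$ are therefore at least
$3-2$, $3-3$ and $6-4$.
\end{proof}

\section{Proof of Theorem \ref{main_thm}}\label{proof_section}

We use the following form of the Hilbert--Mumford criterion \cite{Kem}. A point with non-closed
orbit under a reductive group, in an affine variety, degenerates under a one-parameter subgroup to a
point with closed orbit. The limit is fixed by that subgroup.

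We also use Lemma \ref{min_lemma} for a special test configuration of a member $X$ of $\sN_T$,
comparing it with the constant family. If $\sigma^T$ has negative order on it, then $X$ is
K-unstable. If the order is zero and the central fiber is not isomorphic to $X$, then $X$ is not
K-polystable.

\subsection*{Parts (0), (I) and (IV)}
For $T\in\{0,\I,\IV\}$, the section $\sigma^T$ vanishes along every boundary divisor. Here we use
Lemma \ref{two_lemma}, which excludes the types $(\I,\I)$ and $(\IV,\IV)$. We apply Proposition
\ref{crit_prop} with $F=1$. It shows that all members of $\sN_T$ are K-semistable, and that the
K-polystable ones are the closed points.

Suppose that $X$ is nonsingular and not K-polystable, with $\G_m\subset\Aut(X)$. By \cite{LWX}, it
degenerates $\G_m$-equivariantly to a K-polystable threefold, whose automorphism group then contains
$\G_m^2$. This threefold is nonsingular by the proof of Proposition \ref{crit_prop}. That is
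impossible by \cite{Pro90,KPS}, which proves (0).

For types I and IV, the limits of a linear system of binary quintics under one-parameter subgroups of
$\PGL_2$ are the monomial systems given by its vanishing sequences. The only such limit in $\sN_\I$
has vanishing sequence $(0,1,4,5)$, and this curve lies on a quadric. So a threefold of type I is
non-closed exactly when a line meets $C$ with multiplicity $4$ at one point. The only such limit in
$\sN_\IV$ is $\langle x^5,y^5\rangle$. So a pencil is non-closed exactly when it has one point of
total ramification but not two. This proves (I) and (IV).

\subsection*{Part (II)}
No member of $\sN_\II$ is $\G_m$-invariant. Indeed, we could otherwise assume $z=x^3$ and
$\varphi=y^4$. The weights of $(u_1,u_2,x_0,x_1,x_2)$ would be proportional to $(1,0,5,4,3)$, and $Q$
would be a combination of $u_1x_0$ and $x_2^2$. Such a quadric is singular.

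Over the affine variety $\{P(b)\ne0\}\subset\pr^5$, the group $\G_a^2$ acts on the forms $c$ by
translation along a subbundle. So $\{F_P\ne0\}$ is the quotient of an affine variety by a reductive
group. All its orbits are closed and have finite stabilizers, by the previous paragraph. By
Propositions \ref{crit_prop} and \ref{II_prop}, the threefold $X$ is K-stable if one of the three
invariants $P$ is nonzero.

The three invariants vanish exactly when $z$ has a multiple root at which $\mu$ vanishes. Let $x=0$
be a multiple root of $z$, of multiplicity $k$. It corresponds to the point
$p=(0:1:0:0:0)\in C\cap\ell$, and $k=(\ell\cdot C)_p$. We can write
\[
b_1=\alpha_0x_0+\alpha_1x_1-\beta_1x_2,\qquad b_2=\beta_0x_0+\beta_1x_1.
\]
Then $\mu(0,1)=-3\beta_1$. The tangent hyperplane $T_pQ=\{b_2=0\}$ cuts out
$z\cdot(\beta_0x^2+\beta_1xy)$ on $C$. So $\mu$ vanishes at the root if and only if
$(T_pQ\cdot C)_p=k+2$. Assume this. Then
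\[
Q=u_1(\alpha_0x_0+\alpha_1x_1)+\beta_0u_2x_0+c,\qquad z=\alpha_0x^3+(\alpha_1+\beta_0)x^2y.
\]
Since $Q$ is smooth, $\alpha_1$, $\beta_0$ and the coefficient $c_0$ of $x_2^2$ in $c$ are nonzero.

Suppose that $k=2$. Then $J$ is a nonzero multiple of $(\alpha_1+\beta_0)^4c_0$, so $X$ is
K-semistable by Propositions \ref{crit_prop} and \ref{II_prop}. Give $(u_1,u_2,x_0,x_1,x_2)$ the
weights $(-1,-2,2,1,0)$ and pass to the terms of lowest weight. This preserves $\Sigma$ and
degenerates the pair to
\begin{gather*}
Q_0=\alpha_1u_1x_1+\beta_0u_2x_0+c_0x_2^2,\\
C_0=\{y((\alpha_1+\beta_0)wx^2+c_0y^3)=0\}.
\end{gather*}
The quadric is smooth, and $C_0$ is a line plus a quartic. By Lemma \ref{nef_lemma} and
\eqref{type_eq}, the central fiber has two nodes, both of type II. So $\sigma^\II$ has order $0$, and
$X$ is not K-polystable.

Suppose that $k=3$, so that $\beta_0=-\alpha_1$ and $\alpha_0\ne0$. The weights $(1,0,5,4,3)$ give the
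family
\[
Q_t=\alpha_1(u_1x_1-u_2x_0)+t(\alpha_0u_1x_0+c_0x_2^2)+O(t^2).
\]
The limit curve $C_0=\{\alpha_0wx^3+c_0y^4=0\}$ is smooth. The quadric $Q_0$ has rank $4$, contains
$\Sigma$, and has its vertex off $C_0\cup\ell$. By Lemma \ref{nef_lemma} and \eqref{cone_eq}, the
central fiber has a second node of type IV. Since $\det Q_t$ has a simple zero, $\sigma^\II$ has order
$-16$. Thus $X$ is K-unstable, and (II) is proved.

\subsection*{Part (III)}
We have $P_0=0$ if and only if $\ell$ is tangent to $Z$, and $P_2=0$ if and only if $\ell$ is tangent
to $C$. Suppose that $P_0=P_2=0$. Then $q$ is a cone with vertex $v\in\Gamma$, and $\Lambda$ touches
it at one point. The invariant $P_1$ vanishes if and only if $\Lambda$ meets the ruling $T_v\Gamma$.
This ruling is invariant under the stabilizer of $\ell$ in $\PGL_2$, whose only fixed point on $\ell$
is $\ell\cap Z$. So it is the fiber of $E_\ell$ over that point.

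The tangent lines of $Z$ lie in $V_5$, so a common tangent line of $C$ and $Z$ at a common point
equals $\ell$. We conclude that $P_0=P_1=P_2=0$ if and only if $C$ is tangent to $Z$. In all other
cases $X$ is K-semistable, by Propositions \ref{crit_prop} and \ref{III_prop}.

\emph{The case where $P_0\ne0$ or $P_2\ne0$.} If $P_0\neq0$, take the pole of $\{w=0\}$ with respect
to $Q$. If $P_2\ne0$, take the pole of $\Lambda$ with respect to the conic. For $k=0,2$ this gives an
equivariant map from the affine variety $\{\delta_1\delta_2\rho P_k\ne0\}$ to
$\pr^4\setminus\{w=0\}$. The stabilizer of $\Gamma$ acts transitively on the target, with reductive
isotropy group. So Proposition \ref{crit_prop}~(2) applies to $F_0^2$ and $F_2^2$.

Consider a $\G_m$-invariant triple. The action on $\Gamma$ is nontrivial, since $Q$ is smooth. So we
may assume that the action is diagonal, with distinct weights on the $x_i$, and that
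$\Pi=\{x_0=x_3=0\}$. The quadric $q$ is an eigenvector. Suppose that it is a cone, say
$q=x_1x_3-x_2^2$. The smoothness of $Q$ and of $Q\cap\Pi$ forces both $wx_0$ and $wx_1$ to occur in
$Q$, and their weights differ. Hence $q=x_0x_3-x_1x_2$, and we may take $Q=q+w^2$. This triple is
$C^\circ$, and it has $P_0P_2\ne0$. So a point is non-closed exactly when $C^\circ$ lies in the
boundary of its orbit.

In the two remaining cases, we may assume that
\[
Q=x_1x_3-x_2^2+w(m_0x_0+m_1x_1+m_2x_2+m_3x_3+m_4w),\qquad m_0\ne0,
\]
and that $f_1,f_2$ do not involve $w$. Then $v=(1:0:0:0)$ and $T_v\Gamma=\{w=x_2=x_3=0\}$.

\emph{The case where $P_0=P_2=0$ and $P_1\ne0$.} We move the point of contact of $\Lambda$ to the
ruling $\{x_1=x_2=0\}$. Then $\Pi=\{x_1=x_0+ax_2+bx_3=0\}$. We have $b\ne0$ because
$\Pi\cap\Gamma=\emptyset$, and $m_3\ne bm_0$ because the conic is smooth. The weights
$(1,-1,1,0,-1)$ on $(w,x_0,x_1,x_2,x_3)$ degenerate the triple to
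\[
Q_0=x_1x_3-x_2^2+w(m_0x_0+m_3x_3),\qquad\Gamma_0,\qquad\Pi_0=\{x_1=x_0+bx_3=0\},
\]
where $\Gamma_0$ is the line plus conic of \S\ref{inv_section}. Both $Q_0$ and $Q_0\cap\Pi_0$ are
smooth, and $\Pi_0\cap\Gamma_0=\emptyset$.

The hyperplane section $\{w=0\}$ of $Q_0$ is a cone whose vertex is a smooth point of $\Gamma_0$. So
its strict transform in the blowup along $\Gamma_0$ is $\mathbb F_2$. It lies in the smooth locus and
has degree $-1$ on the rulings. The quadrics through $\Gamma_0$ contract it to a line in the smooth
locus of a one-nodal quintic del Pezzo threefold. The conic embeds as before, and Lemma
\ref{nef_lemma} applies. The central fiber has two nodes, both of type III by the proof of
Proposition \ref{III_prop}. So $\sigma^\III$ has order $0$, and $X$ is not K-polystable.

\emph{The case where $P_0=P_1=P_2=0$.} Now $\Pi=\{x_3=x_0+ax_1+bx_2=0\}$. The weights $(4,0,1,2,3)$
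preserve $\Gamma$ and degenerate $(Q,\Pi)$ to
\[
Q_0=x_1x_3-x_2^2+m_0wx_0,\qquad\Pi_0=\{x_0=x_3=0\}.
\]
Here $\delta_1\rho\ne0$, and $Q_0\cap\Pi_0$ is a double line. Along this arc, $\delta_2$ is a constant
multiple of $t^2(m_1-am_0)^2$.

Lemma \ref{nef_lemma} applies over the whole smooth variety $\{\delta_1\rho\ne0\}$. For a double line,
$Y$ has transversal $A_1$-singularities, so it is still Gorenstein and canonical. By
Kawamata--Viehweg vanishing, the anticanonical models form a flat family of Gorenstein canonical Fano
threefolds over $\{\delta_1\rho\ne0\}$. On this base, $\sigma^\III$ is invertible outside the reduced
irreducible divisor $\{\delta_2=0\}$. Along that divisor it has order $-5$, by \eqref{type_eq}. So it
has order $-10$ on our test configuration, and $X$ is K-unstable. This case occurs, for instance for
$Q=x_1x_3-x_2^2+w(x_0+x_1)$ and $\Pi=\{x_0=x_3=0\}$.

This proves (III) and completes the proof of Theorem \ref{main_thm}. \qed

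\begin{thebibliography}{KLPZ26}

\bibitem[A'C73]{AC}
N.\ A'Campo, \emph{Le nombre de Lefschetz d'une monodromie}, Indag.\ Math.\ \textbf{35} (1973),
113--118.

\bibitem[ACC+23]{ACC}
C.\ Araujo, A.-M.\ Castravet, I.\ Cheltsov, K.\ Fujita, A.-S.\ Kaloghiros, J.\ Martinez-Garcia,
C.\ Shramov, H.\ S\"uss and N.\ Viswanathan, \emph{The Calabi problem for Fano threefolds},
London Math.\ Soc.\ Lecture Note Ser.\ \textbf{485}, Cambridge University Press, 2023.

\bibitem[AW98]{AW}
M.\ Andreatta and J.\ A.\ Wi\'sniewski, \emph{On contractions of smooth varieties}, J.\ Algebraic
Geom.\ \textbf{7} (1998), 253--312.

\bibitem[BKM25]{BKM}
A.\ Bayer, A.\ Kuznetsov and E.\ Macr\`i, \emph{Mukai bundles on Fano threefolds},
arXiv:2402.07154, and \emph{Mukai models of Fano varieties}, arXiv:2501.16157.

\bibitem[BX19]{BX}
H.\ Blum and C.\ Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann.\ of
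Math.\ \textbf{190} (2019), 609--656.

\bibitem[CS23]{CS}
I.\ Cheltsov and C.\ Shramov, \emph{K\"ahler-Einstein Fano threefolds of degree $22$}, J.\ Algebraic
Geom.\ \textbf{32} (2023), 385--428.

\bibitem[DK25]{DK}
E.\ Denisova and A.-S.\ Kaloghiros, \emph{On K-stability of one-nodal prime Fano threefolds of genus
$12$}, arXiv:2506.17649.

\bibitem[Don07]{Don07}
S.\ Donaldson, \emph{A note on the $\alpha$-invariant of the Mukai-Umemura $3$-fold},
arXiv:0711.4357.

\bibitem[Don08]{Don08}
S.\ Donaldson, \emph{K\"ahler geometry on toric manifolds, and some other manifolds with large
symmetry}, Handbook of geometric analysis, No.\ 1, International Press, 2008, 29--75.

\bibitem[Fuj21]{Fuj}
K.\ Fujita, \emph{On Fano threefolds of degree $22$ after Cheltsov and Shramov}, arXiv:2107.04816.

\bibitem[GLP83]{GLP}
L.\ Gruson, R.\ Lazarsfeld and C.\ Peskine, \emph{On a theorem of Castelnuovo, and the equations
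defining space curves}, Invent.\ Math.\ \textbf{72} (1983), 491--506.

\bibitem[GLT15]{GLT}
F.\ Greer, Z.\ Li and Z.\ Tian, \emph{Picard groups on moduli of K3 surfaces with Mukai models},
Int.\ Math.\ Res.\ Not.\ (2015), 7238--7257.

\bibitem[Hat22]{Hat}
M.\ Hattori, \emph{Minimizing CM degree and specially K-stable varieties}, arXiv:2211.03108.

\bibitem[JR11]{JR}
P.\ Jahnke and I.\ Radloff, \emph{Terminal Fano threefolds and their smoothings}, Math.\ Z.\
\textbf{269} (2011), 1129--1136.

\bibitem[Kem78]{Kem}
G.\ Kempf, \emph{Instability in invariant theory}, Ann.\ of Math.\ \textbf{108} (1978), 299--316.

\bibitem[KLPZ26]{KLPZ}
A.-S.\ Kaloghiros, Y.\ Liu, A.\ Petracci and J.\ Zhao, \emph{The boundary of K-moduli of prime Fano
threefolds of genus twelve}, arXiv:2603.29827.

\bibitem[KP01]{KP}
B.\ Kim and R.\ Pandharipande, \emph{The connectedness of the moduli space of maps to homogeneous
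spaces}, Symplectic geometry and mirror symmetry, World Scientific, 2001, 187--201.

\bibitem[KPS18]{KPS}
A.\ Kuznetsov, Y.\ Prokhorov and C.\ Shramov, \emph{Hilbert schemes of lines and conics and
automorphism groups of Fano threefolds}, Jpn.\ J.\ Math.\ \textbf{13} (2018), 109--185.

\bibitem[LWX21]{LWX}
C.\ Li, X.\ Wang and C.\ Xu, \emph{Algebraicity of the metric tangent cones and equivariant
K-stability}, J.\ Amer.\ Math.\ Soc.\ \textbf{34} (2021), 1175--1214.

\bibitem[LXZ22]{LXZ}
Y.\ Liu, C.\ Xu and Z.\ Zhuang, \emph{Finite generation for valuations computing stability thresholds
and applications to K-stability}, Ann.\ of Math.\ \textbf{196} (2022), 507--566.

\bibitem[Muk92]{Muk}
S.\ Mukai, \emph{Fano $3$-folds}, Complex projective geometry, London Math.\ Soc.\ Lecture Note Ser.\
\textbf{179}, Cambridge University Press, 1992, 255--263.

\bibitem[Nam97]{Nam}
Y.\ Namikawa, \emph{Smoothing Fano $3$-folds}, J.\ Algebraic Geom.\ \textbf{6} (1997), 307--324.

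\bibitem[Ott07]{Ott}
G.\ Ottaviani, \emph{Symplectic bundles on the plane, secant varieties and L\"uroth quartics
revisited}, arXiv:math/0702151.

\bibitem[Pro90]{Pro90}
Y.\ Prokhorov, \emph{Automorphism groups of Fano $3$-folds}, Uspekhi Mat.\ Nauk \textbf{45} (1990),
195--196.

\bibitem[Pro16]{Pro16}
Y.\ Prokhorov, \emph{Singular Fano threefolds of genus $12$}, Sb.\ Math.\ \textbf{207} (2016),
983--1009.

\bibitem[RS06]{RS}
G.\ V.\ Ravindra and V.\ Srinivas, \emph{The Grothendieck-Lefschetz theorem for normal projective
varieties}, J.\ Algebraic Geom.\ \textbf{15} (2006), 563--590.

\bibitem[Tia97]{Tian}
G.\ Tian, \emph{K\"ahler-Einstein metrics with positive scalar curvature}, Invent.\ Math.\
\textbf{130} (1997), 1--37.

\bibitem[WX14]{WX}
X.\ Wang and C.\ Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math.\ J.\
\textbf{163} (2014), 2217--2241.

\bibitem[Xu25]{Xu}
C.\ Xu, \emph{K-stability of Fano varieties}, New Mathematical Monographs \textbf{50}, Cambridge
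University Press, 2025.

\end{thebibliography}
\end{document}
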